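# Exact Distance Oracles for Directed Graphs under Any Fixed Number of Edge or Vertex Failures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a directed graph with $n$ vertices and weights in $\{1,\dots,W\}$. For every fixed $f$ and $\varepsilon>0$, we construct an oracle of size $O(n^9(nW)^\varepsilon)$ that reports exact distances in constant time after any $f$ edges or vertices fail. Exact oracles with polylogarithmic query time and a space exponent independent of $f$ were previously known only for edge failures in undirected graphs. The main tool is a restoration lemma for directed graphs: every replacement path is a concatenation of constantly many paths from one dictionary of $O(n^4(nW)^\varepsilon)$ paths.

## 1. Introduction

An *$f$-failure distance oracle* preprocesses a graph $G$. Given vertices $s,t$ and a set $F$ of at most $f$ failures, it returns the distance from $s$ to $t$ in $G-F$.

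Duan and Pettie [DP09] gave an oracle for two failures in directed graphs and raised the problem of handling any fixed number. Duan and Ren [DR22] solved it for edge failures in undirected graphs. To our knowledge, it has remained open for directed graphs, and for vertex failures even in undirected graphs. In those settings, all known exact oracles with polylogarithmic query time use $n^{\Omega(f)}$ space.

The table lists the main exact oracles, with $f$ treated as a constant.

| Source | Graphs | Failures | Space | Query time |
|---|---|---|---|---|
| [DTCR08] | directed | 1 edge or vertex | $O(n^2\log n)$ | $O(1)$ |
| [DP09] | directed | 2 edges or vertices | $O(n^2\log^3 n)$ | $O(\log n)$ |
| [DP09] | directed | $f\ge2$ vertices | $\tilde O(n^f)$ | $\tilde O(1)$ |
| [HT26] | directed | $f\ge 2$ edges | $O(n^{f+2})$ | $O(1)$ |
| [BS19], $0\le\alpha\le1$ | directed | $f$ edges | $\tilde O(Wn^{2+\alpha})$ | $\tilde O(Wn^{2-\alpha})$ |
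| [DR22] | undirected | $f$ edges | $O(n^4)$ | $O(1)$ |
| [DG24] | undirected | $f$ edges | $O(n^2\log^2(nW))$ | $\mathrm{polylog}(nW)$ |
| **This paper** | **directed or undirected** | **$f$ edges or vertices** | $O(n^9(nW)^\varepsilon)$ | $O(1)$ |

The compact oracles for many vertex failures [DGR21, Lon26] are approximate and require undirected graphs.

### Results

We use a word RAM with $\Theta(\log(nW))$-bit words and measure space in words.

**Theorem 1.** Fix an integer $f\ge1$ and $0<\varepsilon\le1$. Every directed or undirected graph with $n$ vertices and weights in $\{1,\dots,W\}$ has a deterministic exact distance oracle for up to $f$ edge or vertex failures, with space $O(n^9(nW)^\varepsilon)$ and query time $O(1)$. The construction time is $n^{O(f)}$ times the space bound.

For polynomially bounded weights, rescaling $\varepsilon$ gives space $O(n^{9+\varepsilon})$ for every fixed $f$. This improves on the $\tilde O(n^f)$ bound for all $f\ge10$. The hidden constants depend on $f$ and $\varepsilon$ and are very large.

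The undirected oracles of [DR22, DG24] rest on the restoration lemma of Afek et al. [ABKCM02]. It says that a shortest path avoiding $f$ edges splits into $f+1$ original shortest paths and $f$ edges.

This is false in directed graphs. Take a long directed path with edges of weight 4. Add an edge $(a,b)$, and edges $(v,a)$ and $(b,v)$ for every path vertex $v$, all of weight 1. When $(a,b)$ fails, the long path becomes shortest, although none of its subpaths was shortest before.

We show that restoration holds if the pieces may come from a larger family. Call a path an *$f$-path* if it is shortest in $G-F$ for some set $F$ of at most $f$ edges, with ties broken as in Section 2.

**Theorem 2 (directed restoration).** Let $G$ be directed, let $f\ge1$ and $L\ge2$ be integers, and put $S=\lceil\log_L(nW)\rceil$. There is a family $\mathcal D$ of $f$-paths, closed under taking subpaths, such that:

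1. every $f$-path is a concatenation of at most $K=2(4S+1)^f$ members of $\mathcal D$;
2. each ordered pair of vertices is joined by at most $M=4n^2SL^2(16f^2L)^{2f^2+1}+2$ members of $\mathcal D$.

### Origin of the ideas

Theorem 2 builds on the method of Bodwin and Wang [BW25]. They partition a replacement path greedily and observe that each fault in a minimal fault set for a piece lies on a shortcut of that piece. The part of a shortcut before its first fault survives the failures. If too many pieces of suitable relative lengths reach the same fault, two such parts splice into a fault-free path that is too short.

Their splice traverses one part backwards, which is impossible in a directed graph. In the example above, arbitrarily many pieces do need the same fault. We instead splice shortcuts that belong to *different fault sets*. This shows that a piece lying between pieces that need the same faults is almost determined by four vertices.

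The oracle uses the maximizing fault sets and the outer recursion of Duan and Ren [DR22]. Their search relies on shortest-path trees, which our dictionary does not have. Section 4 supplies a replacement.

## 2. Conventions

Until Section 5, $G=(V,E)$ is a simple directed graph with $n\ge2$, and only edges fail. Put $\Lambda=nW$. Paths are simple and, unless stated otherwise, have at least one edge.

To break ties, add $2^{-i}$ to the weight of the $i$-th edge. Write $|P|$ for the perturbed length of a walk $P$. Distinct paths have distinct perturbed lengths. Every path satisfies $1\le |P|<\Lambda$, and its true length is $\lfloor |P|\rfloor$. Perturbed lengths are used only in the analysis and in preprocessing.

Let $\pi_F(s,t)$ be the unique shortest path in $G-F$ under perturbed lengths, if one exists. Let $d_F(s,t)$ be the true distance, possibly infinite. Subpaths of $\pi_F(s,t)$ are also shortest in $G-F$.

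## 3. Proof of Theorem 2

### 3.1 The dictionary

A *scale* is one of the $S$ numbers $1,L,\dots,L^{S-1}$. Every path $P$ has a unique scale $r$ with $r\le|P|<rL$.

Let $A$ be a shortest path in $G-F$. Say that $A$ *needs* $F$ if, for each $e\in F$, there is a shorter path with the same endpoints whose only edge in $F$ is $e$. We call such a path an *$e$-shortcut* of $A$.

A path $Q$ is *guarded* if there are a set $F$ with $1\le|F|\le f$, a scale $r$, and a shortest path
$$P=A\circ X\circ Q\circ Y\circ C$$
in $G-F$ such that
$$|A|,|C|<rL,\qquad |X|,|Y|\ge r,\qquad A\text{ and }C\text{ both need }F.$$

Let $\mathcal D$ consist of the guarded paths, the shortest paths of $G$, and the one-edge $f$-paths. A subpath of a guarded path is guarded, since we can enlarge $X$ and $Y$. Hence $\mathcal D$ is closed under subpaths.

### 3.2 Few pieces suffice

Call a path *bad* if it is not in $\mathcal D$, and put $c=4S+1$.

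**Lemma 3.** If $|F|=h\le f$, a shortest path in $G-F$ has fewer than $c^h$ pairwise edge-disjoint bad subpaths.

*Proof.* We use induction on $h$. For $h=0$ there are no bad subpaths.

Let $h\ge1$, and suppose there are $c^h$ edge-disjoint bad subpaths. Group them consecutively to obtain $c$ edge-disjoint subpaths, called blocks, each containing $c^{h-1}$ of them.

Fix a block and an edge $e\in F$. By induction, the block is not shortest in $G-(F\setminus\{e\})$. A shorter path in that graph must use $e$, because the block is shortest in $G-F$. So every block needs $F$.

Since $c>4S$, some five blocks have the same scale $r$. Take the first, third and fifth as $A,Q,C$. The connecting subpaths $X$ and $Y$ contain the second and fourth, so both have length at least $r$. Thus $Q$ is guarded. But $Q$ contains a bad subpath, contradicting closure under subpaths. ∎

Given an $f$-path, repeatedly remove its longest prefix in $\mathcal D$. This is possible because each of its edges is in $\mathcal D$. Let the pieces be $Q_1,\dots,Q_q$. By maximality, $Q_1\circ Q_2,\ Q_3\circ Q_4,\dots$ are bad. Lemma 3 gives $\lfloor q/2\rfloor<c^f$, which proves part 1.

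### 3.3 There are few guarded paths

Fix vertices $x,y$. For every guarded path from $x$ to $y$, fix one witness $(F,r,A,X,Y,C)$. Put $\delta=r/2$. Let $\rho_{\rm left}$ and $\rho_{\rm right}$ be the least multiples of $\delta$ strictly greater than $|A|$ and $|C|$, respectively. Both are at most $2L\delta$.

Classify these guarded paths by the first vertex $x'$ of $A$, the last vertex $y'$ of $C$, and the numbers $r,\rho_{\rm left},\rho_{\rm right}$. There are at most $4n^2SL^2$ classes. At most two members of $\mathcal D$ from $x$ to $y$ are not guarded. Part 2 therefore follows from the next lemma.

**Lemma 4.** Each class has fewer than $(16f^2L)^{2f^2+1}$ members.

*Proof.* Denote the members by $Q_i$, and use the subscript $i$ for their witnesses. Write $F_i=\{e_{i,1},\dots,e_{i,f}\}$, with repetitions if necessary.

**Step 1: blocked edges.** An edge $e$ is *left-blocked for $i$* if every walk in $G-F_i$ that starts at $x'$ and has last edge $e$ has length at least $\rho_{\rm left}+\delta$. It is *right-blocked for $i$* if every walk in $G-F_i$ that has first edge $e$ and ends at $y'$ has length at least $\rho_{\rm right}+\delta$.

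The path $P_i$ is shortest from $x'$ to $y'$ in $G-F_i$, and
$$|A_i|+|X_i|\ge\rho_{\rm left}+\delta,\qquad |Y_i|+|C_i|\ge\rho_{\rm right}+\delta .$$
This has two consequences.

- **(a)** Every edge of $Q_i$ is blocked on both sides for $i$.
- **(b)** Every edge of $G$ is blocked on at least one side for $i$. Otherwise the two walks join along that edge into a walk from $x'$ to $y'$ in $G-F_i$ that is shorter than $P_i$.

**Step 2: colouring pairs.** Suppose $|Q_i|<|Q_j|$. Since $Q_j$ is shortest in $G-F_j$, some $e_{j,k}$ lies on $Q_i$. By (a), it is blocked on both sides for $i$. It differs from $e_{i,k}$, because $Q_i$ avoids $F_i$. By (b), $e_{i,k}$ is blocked for $j$ on some side. Colour the pair $\{i,j\}$ by $k$ and that side. There are $2f$ colours.

We introduce notation for each colour. For the colour $(k,\text{left})$, put $e_i=e_{i,k}$ and $\rho=\rho_{\rm left}$, and call $x'$ the root. Let $R_i$ be the prefix, ending with $e_i$, of a fixed $e_i$-shortcut of $A_i$. For the colour $(k,\text{right})$, make the same definitions in the reversed graph, using $\rho_{\rm right}$, $y'$ and $C_i$.

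In either case, $R_i$ starts at the root and has length less than $\rho$. Its only edge in $F_i$ is its last edge $e_i$. If $\{i,j\}$ has the colour in question, then the following holds for both orders of $i$ and $j$:

> (∗) $e_i\ne e_j$, and every walk from the root with last edge $e_i$ and length less than $\rho+\delta$ meets $F_j$.

In particular, $R_i$ meets $F_j$. Let $p_i(e)$ be the length of the prefix of $R_i$ ending with $e$. Working in the colour of $\{i,j\}$, define
$$z(i,j)=\text{the last edge of }R_i\text{ that lies in }F_j,\qquad \lambda(i,j)=p_i(z(i,j)).$$

We will use the following rule.

> **Splicing rule.** In the colour of $\{i,j\}$, suppose an edge $e$ lies on both $R_i$ and $R_j$, and $p_j(e)<p_i(e)+\delta$. Then $z(i,j)$ equals $e$ or comes after $e$ on $R_i$.

To prove it, follow $R_j$ to the tail of $e$, and then follow $R_i$ to its end. This walk has length $p_j(e)+|R_i|-p_i(e)<\rho+\delta$, so it meets $F_j$ by (∗). The part taken from $R_j$ omits the last edge of $R_j$ and therefore avoids $F_j$. Hence the part taken from $R_i$ meets $F_j$.

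**Step 3: selection.** We select indices in rounds, as in the usual proof of Ramsey's theorem. Start with the set $J$ of all indices in the class.

In a round with $|J|\ge2$, averaging gives an index $a\in J$ such that
$$\lambda(a,j)\le\lambda(j,a) \tag{1}$$
for at least $(|J|-1)/2\ge|J|/4$ other indices $j\in J$. Select $a$. Among those $j$, keep a largest subset on which all of
$$\text{the colour of }\{a,j\},\qquad z(j,a)\in F_a,\qquad \lfloor\lambda(j,a)/\delta\rfloor$$
are constant. This subset becomes the new $J$, and the common colour is the colour of the round. There are at most $2f\cdot f\cdot2L$ possible triples, so $|J|$ shrinks by a factor of at most $16f^2L$.

Suppose the lemma is false. Then we can perform $2f^2+1$ rounds, and some index $j$ survives them all. Some $f+1$ rounds have the same colour. We work in that colour from now on.

**Step 4: two splices.** Since $|F_j|\le f$, two indices $a,b$ selected in those rounds satisfy
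$$z(a,j)=z(b,j)=:u.$$
Say $a$ was selected first. All three pairs among $a,b,j$ have our colour. Both $b$ and $j$ survived the round of $a$, so
$$z(b,a)=z(j,a)=:z,\qquad p_j(z)<p_b(z)+\delta. \tag{2}$$

Apply the splicing rule to $R_b$ and $R_j$ at $z$. It shows that $u=z(b,j)$ equals $z$ or comes after $z$ on $R_b$. If $u=z$, this edge lies in both $F_a\cap R_a$ and $F_j\cap R_j$. Then $e_a=e_j$, contrary to (∗). So $u$ comes strictly after $z$ on $R_b$.

By (1) and (2),
$$p_a(u)=\lambda(a,j)\le\lambda(j,a)=p_j(z)<p_b(z)+\delta<p_b(u)+\delta.$$
Now apply the splicing rule to $R_b$ and $R_a$ at $u$. It shows that $z=z(b,a)$ equals $u$ or comes after $u$ on $R_b$. This is a contradiction. ∎

This completes the proof of Theorem 2.

## 4. From a dictionary to an oracle

**Theorem 5.** Let $\mathcal D$ be a family of $f$-paths, closed under subpaths, with at most $M$ members per ordered pair of endpoints, where $2\le M\le\Lambda^{O(1)}$. Suppose every $f$-path is a concatenation of at most $K$ members. For every $0<\eta\le1$, there is an exact oracle for $f$ edge failures with space
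$$O_{f,\eta}\big((n^3M^3+n^4M^2)(nM)^\eta\big)$$
and query time bounded by a function of $f,\eta,K$.

In this section, hidden constants may depend on $f$ and $\eta$. Members of $\mathcal D$ are referred to by identifiers of $O(1)$ words.

The goal is to list constantly many edges, one of which lies on the replacement path outside its first and last pieces. We can then recurse on both sides of that edge.

### 4.1 Two tools

The *pattern* of an edge with respect to a family of paths is the set of paths that contain it. We need a bound on the number of patterns whose exponent does not depend on $f$. The proof uses an observation familiar from distance preservers [Bod17]: among three paths through two given edges, two visit them in the same order.

**Lemma 6.** Any family of $T\ge1$ $f$-paths has $O(T^3)$ patterns.

*Proof.* For each path $R$ in the family, fix a set $F_R$ of at most $f$ edges such that $R$ is shortest in $G-F_R$. Uniqueness of shortest paths gives:

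> (†) If a subpath of $R$ avoids $F_{R'}$, a subpath of $R'$ avoids $F_R$, and they have the same start and the same end, then they are equal.

Choose one representative edge for each nonempty pattern. Fix $R$, and list the representatives on $R$ in order. It suffices to show that this list has $O(T^2)$ entries.

An *$R'$-run* is a maximal sequence of consecutive entries that lie on $R'$. Consecutive entries have different patterns, so each gap in the list borders a run of some $R'$. It therefore suffices to show that each $R'$ has $O(T)$ runs.

Choose one edge from each $R'$-run. Deleting $F_{R'}$ from $R$, and $F_R$ from $R'$, leaves at most $f+1$ segments of each path and removes no chosen edge. Fix a segment $Z$ of $R$ and a segment $Z'$ of $R'$. Let $g_1,\dots,g_p$ be the chosen edges lying on both, in their order on $Z$. Between any two of them, $Z$ has an edge outside $R'$. By (†), they occur in the reverse order on $Z'$.

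Let $Q$ be any path in the family. Label each $g_i\in Q$ by the three segments containing it in
$$Z-F_Q,\qquad Z'-F_Q,\qquad Q-(F_R\cup F_{R'}).$$
There are $O(f^3)$ labels. Suppose $g_i$ and $g_j$ have the same label, with $i<j$. The path $Q$ visits them in the same order as one of $Z,Z'$. By (†), it contains the corresponding subpath, and hence all of $g_i,\dots,g_j$.

Thus $\{i:g_i\in Q\}$ is a union of $O(f^3)$ intervals. Consecutive $g_i$ have different patterns, so $p=O(f^3T)$. Summing over the at most $(f+1)^2$ pairs $Z,Z'$ finishes the proof. ∎

The second tool is the maximizer idea of [DR22]. Let $s\ne t$, and let $\Pi$ be a partition of $E$ into cells. The *$\Pi$-table for $(s,t)$* has one record for each sequence of at most $f$ cells.

To form a record, choose a set $F^*$ of at most $f$ edges from the union of those cells that maximizes the perturbed distance from $s$ to $t$ in $G-F^*$. The value $\infty$ is allowed. Store $F^*$ and $d_{F^*}(s,t)$. If $\pi_{F^*}(s,t)$ exists and belongs to $\mathcal D$, store its identifier too.

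The table has size $O(|\Pi|^f)$. The *record of $F$* is the one indexed by the cells containing the edges of $F$.

**Lemma 7.** The record of $F$ satisfies $d_{F^*}(s,t)\ge d_F(s,t)$. If $P=\pi_F(s,t)$ exists, then either $P=\pi_{F^*}(s,t)$, or $P$ contains an edge $g\in F^*$ that shares a cell with some $e\in F$.

*Proof.* The set $F$ is a candidate in the maximization, which gives the inequality. If $P$ avoids $F^*$, the two perturbed distances are equal, so the two paths are equal. Otherwise $P$ contains an edge of $F^*$, and every such edge shares a cell with an edge of $F$. ∎

### 4.2 Identifying one piece

**Lemma 8.** In space $O(n^3M^3(nM)^\eta)$ we can support a constant-time operation $\mathrm{Locate}(s,t,F)$ that lists $O(1)$ members of $\mathcal D$ from $s$ to $t$. If $\pi_F(s,t)\in\mathcal D$, this path is on the list.

*Proof.* We use a chaining argument. For $s=t$ the list is empty, so fix $s\ne t$. Put
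$$\tau=\lceil6/\eta\rceil,\qquad H=f\tau^2,\qquad b=\lceil M^{1/H}\rceil.$$
We build a tree whose nodes are pairs $(\mathcal Q,h)$, where $\mathcal Q$ is a set of at most $b^h$ paths. The root has $h=H$ and contains all members of $\mathcal D$ from $s$ to $t$. A path *separates* two edges if it contains exactly one of them.

**Partitions at a node.** Let $h'=\max(\tau,h+1)$. We construct partitions $\Pi_\tau,\dots,\Pi_{h'}$ of $E$, each refining the previous one, such that:

- (i) two edges in one cell of $\Pi_k$ are separated by at most $b^{h-k}$ paths of $\mathcal Q$;
- (ii) $|\Pi_k|=O(b^{3k}\log^3n)$.

For each $k$, consider the pairs of edges separated by more than $b^{h-k}$ paths. There are fewer than $n^4$ such pairs, and each is separated by more than a $b^{-k}$ fraction of $\mathcal Q$. By averaging, we can repeatedly pick a path that separates at least a $b^{-k}$ fraction of the remaining pairs. So $O(b^k\log n)$ paths separate them all.

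Let $\Pi_k$ be the partition by patterns with respect to all paths picked for $\tau,\dots,k$. Then (i) holds, and Lemma 6 gives (ii). By (i), no path of $\mathcal Q$ separates two edges in one cell of $\Pi_{h'}$.

**Children.** Fix a representative edge in each cell. For $\tau\le k\le h$ and each cell $Z$ of $\Pi_{k+1}$, create a child $(\mathcal Q_Z,h-k)$. The set $\mathcal Q_Z$ consists of the paths of $\mathcal Q$ that separate the representative of $Z$ from the representative of the $\Pi_k$-cell containing $Z$. By (i), $|\mathcal Q_Z|\le b^{h-k}$. The tree has depth at most $H/\tau=f\tau$.

**Stored data.** Each node stores the $\Pi_\tau$-table for $(s,t)$. It also stores a static hash table [FKS84] that maps an edge to its cells and to the corresponding children. Edges on no path of $\mathcal Q$ share one default entry, so the hash table has size $O(nb^h)$.

**Query.** Start at the root. At each visited node, read the record of $F$ and output its path, if it has one. Then visit the children corresponding to all cells that contain an edge of $F\cup F^*$. The branching and the depth are constant.

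Suppose $P=\pi_F(s,t)$ belongs to $\mathcal Q$ at a visited node but is not output there. Lemma 7 gives edges $g\in P\cap F^*$ and $e\in F$ in one cell of $\Pi_\tau$. Let $g_k$ and $e_k$ be the representatives of their $\Pi_k$-cells, and consider the sequence
$$g,\ g_{h'},\ \dots,\ g_\tau=e_\tau,\ \dots,\ e_{h'},\ e.$$
The path $P$ contains $g$ but not $e$, so it separates two consecutive terms. It separates neither $g,g_{h'}$ nor $e_{h'},e$. Hence $P$ belongs to a visited child. Since the tree is finite, $P$ is eventually output.

**Space.** Give the node $(\mathcal Q,h)$ weight $b^{3h}$. By (ii), its children have total weight
$$\sum_{k=\tau}^{h}O(b^{3k+3}\log^3n)\,b^{3(h-k)}=O(b^3\log^3n)\,b^{3h}.$$
The whole tree therefore has weight $O(b^{3H+3f\tau}\log^{O(1)}n)$. Each node uses space at most its weight times $O(nb^{3f\tau}\log^{3f}n)$. The space for the pair $(s,t)$ is thus
$$O(nb^{3H+6f\tau}\log^{O(1)}n)=O(nM^{3+6/\tau}\log^{O(1)}n).$$
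Summing over all pairs gives the stated bound. ∎

### 4.3 Finding an edge outside the end pieces

**Lemma 9.** In additional space $O(n^4M^2(nM)^\eta)$ we can support a constant-time operation $\mathrm{Split}(s,t,F)$ for $s\ne t$. It reports $O(1)$ numbers, each at least $d_F(s,t)$, and $O(1)$ edges outside $F$.

Suppose $P=\pi_F(s,t)$ exists, and let $Q$ and $Q'$ be its longest prefix and longest suffix in $\mathcal D$. Then either $d_F(s,t)$ is reported, or some reported edge lies on $P$ but on neither $Q$ nor $Q'$.

*Proof.* In this proof, put $H=\lceil12f/\eta\rceil$ and $b=\lceil(nM)^{1/H}\rceil$.

**Interval trees.** For each $s$, sort the at most $nM$ members of $\mathcal D$ starting at $s$ lexicographically, as sequences of edges. The members with any given prefix are then consecutive.

Starting with the whole list, divide each interval $I$ with $|I|>1$ into $\min(b,|I|)$ child intervals of nearly equal size. This gives a tree with $O(nM)$ intervals and depth at most $H$.

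The *pivots* of $I$ are the first members of its children. If $I$ is a singleton, its only member is its pivot. For each pair of pivots, possibly equal, take their longest common prefix if it is nonempty. Let $\Pi_I$ be the partition of $E$ by patterns with respect to these at most $b^2$ paths. By Lemma 6, $|\Pi_I|=O(b^6)$.

> **Claim.** For each interval $I$ and each $A\in\mathcal D$ starting at $s$, there is a set $\mathrm{next}(I,A)$ of at most two children of $I$ with the following property. If $Q\in I$ has prefix $A$, and the last edge of $A$ shares a $\Pi_I$-cell with an edge $e\notin Q$, then $Q$ lies in one of these children.

To prove the claim, let $I_A$ be the interval of members of $I$ with prefix $A$. Assume it is nonempty. If it contains no pivot, it lies within one child, and we take that child.

Otherwise let $A'$ be the longest common prefix of the first and last pivots in $I_A$. Then $A'$ has prefix $A$, and the interval $I_{A'}\subseteq I_A$ contains all pivots in $I_A$. So $I_A\setminus I_{A'}$ consists of at most two intervals without pivots. Each lies within one child, and we take these children. The path $A'$ is one of those defining $\Pi_I$, and it contains the last edge of $A$. It therefore contains $e$. Thus $Q\notin I_{A'}$, which proves the claim.

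**Stored data.** Build the symmetric structure for the members of $\mathcal D$ ending at each vertex $t$, reading paths backwards. Store:

- all sets $\mathrm{next}(I,A)$, in space $O(n^3M^2)$;
- the cell of every edge in every $\Pi_I$, in space $O(n^4M)$;
- for all $s\ne t$, every interval $I$ of paths from $s$, and every interval $J$ of paths to $t$, the table for $(s,t)$ of the common refinement of $\Pi_I$ and $\Pi_J$.

Index the cells of a common refinement by pairs of cells. There are $O(n^2(nM)^2)$ tables, each of size $O(b^{12f})=O((nM)^\eta)$. This gives the space bound.

**Query.** If the list of $s$ or of $t$ is empty, there is no path from $s$ to $t$, and we report nothing. Otherwise start at the pair of root intervals.

At a pair $(I,J)$, read the record of $F$. Report $d_{F^*}(s,t)$ and the edges of $F^*\setminus F$. Then, for each edge $(u,v)\in F^*$:

- visit $(I',J)$ for all $A\in\mathrm{Locate}(s,v,F)$ and $I'\in\mathrm{next}(I,A)$;
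- visit $(I,J')$ for all $B\in\mathrm{Locate}(u,t,F)$ and $J'\in\mathrm{next}(J,B)$.

The branching is constant and the depth is at most $2H$. By Lemma 7, every reported number is at least $d_F(s,t)$.

**Correctness.** Take a deepest visited pair $(I,J)$ with $Q\in I$ and $Q'\in J$. The pair of roots shows that one exists. Suppose $d_F(s,t)$ is not reported there. Lemma 7 gives an edge $g=(u,v)\in P\cap F^*$ that shares a cell with some $e\in F$ in both $\Pi_I$ and $\Pi_J$. Since $P$ avoids $F$, the edge $g$ is reported.

Suppose $g\in Q$. Then $A=\pi_F(s,v)$ is a prefix of $Q$, so it belongs to $\mathcal D$ and is listed by $\mathrm{Locate}(s,v,F)$. Since $e\notin Q$, the claim gives a visited pair $(I',J)$ with $Q\in I'$. This contradicts the choice of $(I,J)$. Hence $g\notin Q$, and symmetrically $g\notin Q'$. ∎

### 4.4 Proof of Theorem 5

For a fixed query set $F$, define $\mathrm{Dist}(s,t,k)$ as follows. If $s=t$, return $0$. Otherwise, if $k=0$, return $\infty$. In the remaining case, call $\mathrm{Split}(s,t,F)$. Return the minimum of the reported numbers and of
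$$\mathrm{Dist}(s,u,k-1)+w(u,v)+\mathrm{Dist}(v,t,k-1)$$
over the reported edges $(u,v)$. Here $w$ is the true weight, and an empty minimum is $\infty$.

Reported edges lie outside $F$. So, by induction, the returned value is never less than $d_F(s,t)$.

We show by induction on $k$ that equality holds whenever $P=\pi_F(s,t)$ is a concatenation of at most $k$ members of $\mathcal D$. The empty path counts as a concatenation of zero members, and equality is immediate for it. Equality also holds if $\mathrm{Split}$ reports $d_F(s,t)$.

Otherwise, by Lemma 9, some reported edge $(u,v)$ lies on $P$ outside $Q$ and $Q'$. The first piece of the concatenation is contained in $Q$, and the last is contained in $Q'$. So $(u,v)$ lies in neither piece. By closure under subpaths, each of $P[s,u]$ and $P[v,t]$ is a concatenation of at most $k-1$ members. Both recursive values are exact by induction.

Thus $\mathrm{Dist}(s,t,K)=d_F(s,t)$. The recursion has constant branching and depth at most $K$. ∎

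## 5. Proof of Theorem 1

**Directed edge failures.** Apply Theorem 2 with
$$L=\lceil\Lambda^\theta\rceil,\qquad \theta=\frac{\varepsilon}{6(2f^2+3)}.$$
Then $S\le\lceil1/\theta\rceil$, so $K=O(1)$ and $M=O(n^2\Lambda^{\varepsilon/6})$. In particular, $nM=O(\Lambda^4)$. Theorem 5 with $\eta=\varepsilon/8$ gives constant query time and space
$$O(n^9\Lambda^{\varepsilon/2}\cdot\Lambda^{\varepsilon/2})=O(n^9\Lambda^\varepsilon).$$

**Construction.** Enumerate all fault sets of size at most $f$ and compute their shortest paths. The dictionary is then found by testing the definition of a guarded path, and each record is found by exhaustive maximization. The greedy choices, partitions and hash tables are computable deterministically in polynomial time. The total time is $n^{O(f)}$ times the space bound.

**Undirected graphs.** Replace each edge by two opposite arcs. An edge failure becomes two arc failures.

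**Vertex failures.** Replace each vertex $v$ by an arc $(v^-,v^+)$ of weight 1. Replace each arc $(u,v)$ of weight $w$ by an arc $(u^+,v^-)$ of weight $2w-1$. The failure of $v$ becomes the failure of $(v^-,v^+)$. For surviving vertices $s$ and $t$, the distance from $s^-$ to $t^-$ is twice the required distance.

These reductions increase $n$, $W$ and $f$ by at most a factor of two each. ∎

## 6. Remaining questions

We have not shown that the exponent 9 is necessary, and near-quadratic space may be possible. Our proof also leaves open whether the factor $W^\varepsilon$ can be removed, and whether the exponent of the construction time can be made independent of $f$.
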